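\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newcounter{steps}[thm]
\newtheorem{step}[steps]{Step}
\newcommand{\on}{\operatorname}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fL}{\mathfrak L}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\renewcommand{\mod}{\text{--}\mathsf{mod}}
\newcommand{\gmod}{\widehat{\fg}_{\kappa}\mod}
\newcommand{\KM}{\mathsf{KM}}
\newcommand{\HC}{\mathcal{HC}}
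\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\TwoHom}{\mathsf{Hom}}
\newcommand{\RHom}{\underline{\on{Hom}}}
\newcommand{\wt}{\on{wt}}
\newcommand{\Av}{\on{Av}}
\newcommand{\gr}{\on{gr}}

\begin{document}

\title{Kac-Moody models of categorical representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple, simply connected group. We show that every DG category with an action of the loop group of $G$ is generated by the images of equivariant functors from Kac-Moody representations, provided that the shifted level is irrational or has numerator at least the Coxeter number. In particular, the functor of weak coinvariants kills no non-zero category at these levels. No bound on the ramification is imposed, and some condition on the level is necessary.

The main step is a form of Beilinson-Bernstein localization at non-critical level for wildly ramified types. As a second application, we recover every restricted categorical representation from the corresponding module over the category of affine Harish-Chandra bimodules.
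\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

Let $k$ be an algebraically closed field of characteristic zero and let $K=k((t))$. Let $G$ be a simple, simply connected group over $k$, with Coxeter number $h$ and dual Coxeter number $h^\vee$. We normalize the invariant form $(-,-)$ on $\fg$ so that long roots have square length $2$.

A \emph{level} is a scalar $\kappa\in k$, and we write:
\[
c=\kappa+h^\vee,
\]
so $c=0$ is the critical level. Let $G(K)\mod_\kappa$ be the 2-category of DG categories with a strong $G(K)$-action of level $\kappa$. Its most important object is the renormalized category $\gmod$ of Kac-Moody representations. Following \cite{methods}, we form:
\[
\KM(\sC)=\TwoHom_{G(K)}(\gmod,\sC),\qquad \HC_\kappa=\KM(\gmod).
\]
The first is the \emph{Kac-Moody model} of $\sC\in G(K)\mod_\kappa$. It is a module over the second, the monoidal category of \emph{affine Harish-Chandra bimodules}.

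\subsection{}

How much of $\sC$ does $\KM(\sC)$ remember?

For an affine algebraic group, it remembers everything. By a theorem of Beraldo \cite{beraldo}, based on Gaitsgory's 1-affineness theorem \cite{shvcat}, categorical representations are the same as module categories over Harish-Chandra bimodules.

For $G(K)$, Raskin's theory \cite{methods} identifies $\KM(\sC)$ with a category of weak coinvariants. However, as noted in \S 7 of \emph{loc.\ cit.}, weak invariants and coinvariants for group indschemes need not be conservative. So it is not even clear that $\KM(\sC)$ is non-zero when $\sC$ is.

The question matters for quantum local geometric Langlands. That conjecture is characterized by the requirement that Kac-Moody models for $G$ match Whittaker models for the dual group (see \cite{quantum} and the introduction to \cite{local-global}). This requirement says nothing about a category whose models vanish.

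\subsection{Main result}

\begin{defin}
The level $\kappa$ is \emph{good} if $c\notin\bQ$, or if $c=\pm p/q$ in lowest terms with $p\geq h$.
\end{defin}

\begin{thm}\label{t:main}
Suppose $\kappa$ is good. Then every $\sC\in G(K)\mod_\kappa$ is generated under colimits by the essential images of the equivariant functors $\gmod\to\sC$. In particular, $\KM(\sC)=0$ only if $\sC=0$.
\end{thm}

This has the following consequences. Subcategories are understood to be full and closed under colimits.

\begin{cor}\label{c:main}
Suppose $\kappa$ is good and $\sC\in G(K)\mod_\kappa$.
\begin{enumerate}
\item The assignment $\sC'\mapsto\KM(\sC')$ is a bijection from $G(K)$-stable subcategories of $\sC$ to $\HC_\kappa$-stable subcategories of $\KM(\sC)$.
\item A morphism in $G(K)\mod_\kappa$ with a right adjoint in $G(K)\mod_\kappa$ is an equivalence if and only if it induces an equivalence of Kac-Moody models.
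\item An object of $D_\kappa(G(K))$ that acts by zero on $\gmod$ is zero.
\end{enumerate}
\end{cor}

The last statement is a form of $D$-affineness for the loop group. It covers objects in cohomological degree $-\infty$, which the usual exactness arguments do not see.

The hypothesis on the level cannot be removed:

\begin{prop}\label{p:bad}
If $c\in\bZ$ and $0<|c|<h^\vee$, then $\Vect\in G(K)\mod_\kappa$ has zero Kac-Moody model.
\end{prop}

So for simply-laced $G$ and non-critical integral $\kappa$, the conclusion of Theorem \ref{t:main} holds exactly when $\kappa$ is good.

\subsection{Localization}

In \S\ref{s:types} we define \emph{types} $\tau$ for $G(K)$. A type consists roughly of the polar part of a formal connection and a formal monodromy. It determines a category $\sQ_\tau$ of twisted $D$-modules on the quotient of $G(K)$ by a compact open subgroup. When the polar part is zero, $\sQ_\tau$ is a category of monodromic $D$-modules on the enhanced affine flag variety.

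\begin{thm}\label{t:loc}
Suppose $\kappa$ is good. For every type $\tau$, there are equivariant functors:
\[
\Gamma:\sQ_\tau\to\gmod,\qquad \Gamma^\dagger:\gmod\to\sQ_\tau
\]
such that $\on{id}_{\sQ_\tau}$ is a direct summand of $\Gamma^\dagger\Gamma$.
\end{thm}

We show that every non-zero category contains a type after extending the ground field. Theorem \ref{t:main} then follows formally.

\subsection{Reconstruction}

Say $\sC$ is a \emph{summand} of $\sC'$ if $\on{id}_\sC$ is a direct summand of an equivariant functor factoring through $\sC'$. We define \emph{restricted} categories to be the smallest class in $G(K)\mod_\kappa$ that contains $\sQ_\tau\otimes\sD$ for all types $\tau$ and DG categories $\sD$, and that is closed under colimits and summands. The name is borrowed from the theory of restricted variation \cite{icm}.

Examples include $D$-modules on the affine Grassmannian and on the affine flag variety, and every category induced from a module over the Hecke category $\mathsf{End}_{G(K)}(\sQ_\tau)$ of a type.

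\begin{thm}\label{t:morita}
Suppose $\kappa$ is good and $\sC$ is restricted. Then the functor:
\[
\gmod\underset{\HC_\kappa}{\otimes}\KM(\sC)\to\sC
\]
is an equivalence. Consequently, for every $\sC'\in G(K)\mod_\kappa$:
\[
\TwoHom_{G(K)}(\sC,\sC')\simeq\TwoHom_{\HC_\kappa}(\KM(\sC),\KM(\sC')).
\]
\end{thm}

\begin{rem}
Theorem \ref{t:main} holds for all $\sC$, but we do not prove Theorem \ref{t:morita} for all $\sC$. That would require control of families in which the pole order jumps, and our method does not provide it. We also do not determine the exact set of rational levels at which Theorem \ref{t:main} fails.
\end{rem}

\subsection{Method}

Theorem \ref{t:loc} comes down to computing $\on{Ext}$s between a module induced from a type and its $G(K)$-translates. In the tame case, one uses the Sugawara grading. In the wild case, the induced module is not graded.

We get around this by contracting $\widehat\fg_\kappa$ to the semidirect product of a twisted affine algebra and an infinite-dimensional Heisenberg algebra. The contraction has its own Sugawara operator, with the same shifted level $c$. It forces any non-zero $\on{Ext}$ to have a weight given by a difference of two squared distances in an apartment. This weight must be non-negative at two points where it has opposite signs, and the required vanishing follows. The argument treats positive and negative levels at once.

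\subsection{Relation to earlier work}

For zero polar part and negative level, Theorem \ref{t:loc} is essentially the localization theorem of Kashiwara-Tanisaki \cite{kt} and Beilinson-Drinfeld \cite[\S 7.15]{hitchin}. Campbell-Dhillon \cite{cd} used localization to describe tamely ramified blocks of $\HC_\kappa$. At critical level, wildly ramified Kac-Moody representations were studied by categorical methods in \cite{gl2}, \cite{yang} and \cite{ry}.

The material of \S\ref{s:types} is modeled on the $p$-adic theory of Moy-Prasad \cite{mp}, Yu \cite{yu}, Kim-Yu \cite{ky} and Fintzen \cite{fintzen}. The first step of that theory was categorified by Yang \cite{yang}, and an inductive passage to twisted Levi subgroups, joint with Dhillon and Varshavsky, is announced in \cite{yang2}. We prove what we need directly. The use of Heisenberg groups in this subject goes back at least to \cite{gl2}, and the decoupling of free fields in \S\ref{s:ext} is a standard device from vertex algebra theory.

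\subsection{Conventions}

DG categories are cocomplete and functors are continuous. We write $\RHom$ for $\on{Hom}$-complexes, $\star$ for convolution, and $\Av_*$ for $*$-averaging. We refer to \cite{beraldo} and \cite{methods} for group actions on categories.

We use two facts from \cite{methods}. First, $\KM$ commutes with colimits and with tensoring by DG categories (\S\S 7--8, and \S 11 for the twisting). Second, modules induced from characters of compact open subalgebras are compact in $\gmod$, and $\RHom$ from such a module to a smooth module is continuous Lie algebra cohomology (\S\S 4, 9).

Field extensions $k'/k$ are algebraically closed, and $\sC_{k'}$ denotes extension of scalars.

\section{Types}\label{s:types}

\subsection{}

In this section, we define types and show that they detect non-zero categories. The level is arbitrary.

\subsection{Gradings}

Fix a maximal torus $T\subset G$. For $x\in\ft_\bQ=X_*(T)\otimes\bQ$, let $D_x=t\partial_t+\on{ad}x$. Its eigenspaces $\fg_{x,j}\subset\fg[t,t^{-1}]$ grade $\fg((t))$, and we use the evident notation $\fg_{x,>j}$ for the corresponding filtration. Let $L_x\subset G(K)$ be the subgroup commuting with $D_x$. It is connected reductive, and $L_x\ltimes\exp(\fg_{x,>0})$ is a parahoric subgroup.

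Let $\langle a,b\rangle$ be the constant term of $(a,b)$. The cocycle defining $\widehat\fg_\kappa$ is $\kappa\langle t\partial_ta,b\rangle$. It vanishes on $\ft\oplus\fg_{x,>0}$. In the splitting:
\begin{equation}\label{eq:split}
a\mapsto a-\kappa\langle x,a\rangle\cdot 1
\end{equation}
it becomes $\kappa\langle D_xa,b\rangle$, which vanishes on $\fg_{x,\geq0}$. So a level $\kappa$ action restricts to an ordinary action of each parahoric. For subgroups of $T\ltimes\exp(\fg_{x,>0})$, we always use the standard splitting.

\subsection{Polar elements}\label{ss:polar}

Let $X=\sum_{r\in\bQ_{>0}}X_r$ be a finite sum of commuting semisimple elements of $\fg((t))$. Suppose that the set:
\[
\sA_X=\{x\in\ft_\bQ\mid X_r\in\fg_{x,-r}\text{ for all }r\}
\]
is non-empty. Let $T_X$ be the identity component of the centralizer of the $X_r$ in $T$, so $\sA_X$ is an affine space under $\ft_{X,\bQ}$. For $x\in\sA_X$, let $L_{X,x}$ be the centralizer of the $X_r$ in $L_x$.

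We say $X$ is a \emph{polar element} if $T_X$ is a maximal torus of $L_{X,x}$. This does not depend on $x$, because the gradings for different $x\in\sA_X$ agree on $T_X$-invariants.

If $X_r\neq0$, then some basic invariant polynomial, of degree $m$ say, is non-zero on $X_r$. Its value is a multiple of $t^{-rm}$. Therefore $r\in\frac1N\bZ$, with $N$ depending only on $G$.

Let $\fg^{(0)}$ be the centralizer of all the $X_r$. For $r>0$, let $\fg^{(r)}$ be the image of $\on{ad}X_r$ on the centralizer of $\{X_s\}_{s>r}$. This gives an orthogonal decomposition $\fg((t))=\oplus_{r\geq0}\fg^{(r)}$ into $K$-subspaces, graded by each $D_x$. We have:
\[
[\fg^{(r)},\fg^{(r')}]\subset\fg^{(r)}\ \text{ for }r>r',\qquad [\fg^{(r)},\fg^{(r)}]\subset\oplus_{s\leq r}\fg^{(s)}.
\]

A \emph{weight vector} is a homogeneous $T_X$-eigenvector $a$ in some $\fg^{(r)}$. Its \emph{weight} is the affine function on $\sA_X$:
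\[
\wt_a(x)=\deg_x(a)-r/2.
\]
The linear part $d\wt_a$ is the character by which $T_X$ acts on $a$. Set $\theta=\theta_X=\langle X,-\rangle$. For weight vectors $a\in\fg^{(r)}$ and $b\in\fg^{(r')}$, the above inclusions and the identity $\theta([a,b])=\langle[X,a],b\rangle$ give the following rules.
\begin{enumerate}
\item[(W1)] If $r=0$ or $r'=0$, then $[a,b]$ has weight $\wt_a+\wt_b$. Otherwise, the weights of its components exceed $\wt_a+\wt_b$ by positive constants.
\item[(W2)] $\theta([a,b])=0$ unless $r=r'>0$ and $\wt_a+\wt_b$ is a constant $\leq0$. For $r>0$, this form pairs opposite weight spaces of $\fg^{(r)}$ perfectly.
\end{enumerate}
In particular, the multiset of weights is symmetric under negation.

\subsection{Heisenberg groups}

For $x\in\sA_X$, let $\fh_x$ be the closed span of the weight vectors that are positive at $x$. Let $V_x$ be the span of those in $\oplus_{r>0}\fg^{(r)}$ that vanish at $x$. Set:
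\[
\fs_x=\fh_x\oplus V_x,\qquad H_x=\exp(\fh_x),\qquad S_x=L_{X,x}\ltimes\exp(\fs_x).
\]
By (W1) and (W2), $H_x$ is normal in $S_x$, $\theta$ is an $S_x$-invariant character of $\fh_x$, and $\theta([-,-])$ is a symplectic form on $V_x$. We write $\sC^{H_x,\theta}$ for the objects that are equivariant against the corresponding exponential $D$-module. The Heisenberg group of $V_x$ acts on this category with exponential central character.

We recall the categorical Stone-von Neumann theorem, which is a consequence of the Fourier transform \cite{beraldo}. Let $W$ be the Weyl algebra of $V_x$. Then $W\mod$ carries a strong action of the semidirect product of $Sp(V_x)$ and the Heisenberg group. The action identifies $D$-modules on the Heisenberg group with exponential central character and endofunctors of $W\mod$. The invariants of $W\mod$ for a Lagrangian form a copy of $\Vect$, and averaging from one Lagrangian to another is an equivalence.

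Therefore, there is an $L_{X,x}$-category $\sC'$ with an equivariant decomposition:
\begin{equation}\label{eq:svn}
\sC^{H_x,\theta}\simeq W\mod\otimes\sC',
\end{equation}
where the Heisenberg group acts on the first factor only.

\subsection{Chambers and types}

The zero loci of non-constant weights are the \emph{walls} of $\sA_X$. Those coming from $\fg^{(0)}$ are \emph{root walls}. A point is \emph{generic} if it lies on no wall.

For generic $x$, we have $L_{X,x}^\circ=T_X$, and $V=V_x$ is independent of $x$ and fixed by $T_X$. Choose a Lagrangian $\Lambda\subset V$, and set:
\[
\fj_x=\fh_x\oplus\Lambda,\qquad J_x=\exp(\fj_x).
\]
Then $\theta$ is a character of $\fj_x$, and $T_X$ acts on $\sC^{J_x,\theta}$.

Let $\chi\in\ft_X^*/X^*(T_X)$, which we also view as a character sheaf on $T_X$. Let $e_\chi\in D(T_X)$ be the projector onto $\chi$-monodromic objects. Under the Mellin transform $D(T_X)\simeq\mathsf{QCoh}(\ft_X^*/X^*(T_X))$, it is local cohomology at $\chi$.

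\begin{defin}
A \emph{type} is a triple $\tau=(X,x,\chi)$, with $x\in\sA_X$ generic. We set $\sC^\tau=e_\chi\star\sC^{J_x,\theta}$.
\end{defin}

The functor $\sC\mapsto\sC^{J_x,\theta}$ is corepresented by $\sQ=D_\kappa(G(K)/J_x,\theta)$, with universal object $\delta$. The functor $\sC\mapsto\sC^\tau$ is corepresented by the right monodromic part $\sQ_\tau\subset\sQ$, with universal object $\delta_\tau=e_\chi\star\delta$.

\begin{lem}\label{l:wall}
Let $x_0\in\sA_X$, and let $x^\pm=x_0\pm\epsilon\mu$ be generic, with $\epsilon>0$ small.
\begin{enumerate}
\item If $\sC^{H_{x_0},\theta}\neq0$, then $\sC^{J_{x^+},\theta}\neq0$.
\item The functor $\Av_*:\sC^{(X,x^-,\chi)}\to\sC^{(X,x^+,\chi)}$ is an equivalence.
\end{enumerate}
In particular, $\sQ_{(X,x,\chi)}$ is independent of $x$ up to equivalence.
\end{lem}

\begin{proof}
Decompose $V_{x_0}=V^+\oplus V\oplus V^-$ by the sign of $\mu$. Then $\Lambda^\pm=V^\pm\oplus\Lambda$ are Lagrangians. Let $U^\pm\subset L_{X,x_0}^\circ$ be the opposite maximal unipotent subgroups defined by $\mu$. We have:
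\[
J_{x^\pm}=U^\pm\ltimes\exp(\fh_{x_0}\oplus\Lambda^\pm).
\]
Apply \eqref{eq:svn} at $x_0$. The group $T_XU^\pm$ acts on $W\mod^{\Lambda^\pm}\simeq\Vect$ through a character sheaf, which is necessarily trivial on $U^\pm$. So $\sC^{J_{x^\pm},\theta}\simeq(\sC')^{U^\pm}$. A non-zero categorical representation of a connected reductive group has non-zero invariants for a maximal unipotent subgroup \cite{bgo}. This gives (1).

The averaging functor is the composite of averaging over $\Lambda^+$, which affects only the first factor of \eqref{eq:svn}, and averaging over $U^+$. So it is identified with $\Av_*:(\sC')^{U^-}\to(\sC')^{U^+}$, compatibly with $T_X$ up to a twist by a character sheaf.

On objects equivariant against any character sheaf of $T_X$, this functor is convolution with a costandard object of a twisted finite Hecke category. It is therefore an equivalence (\cite{bb}, \cite[\S 3]{ly}). The monodromic subcategory is functorially monadic over the equivariant category, so (2) follows.
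\end{proof}

\subsection{Exhaustion}

\begin{prop}\label{p:exhaust}
For $\sC\neq0$, there is a type $\tau$ over some extension $k'/k$ with $\sC_{k'}^\tau\neq0$.
\end{prop}

\begin{proof}
We use the following observation. If a vector group or a torus acts on a non-zero category, then after extending $k$ there is a non-zero object equivariant against some character sheaf. Indeed, on the Fourier or Mellin side, the unit object lies in the subcategory generated by field-valued points. We extend $k$ without changing notation.

\begin{step}
Let $X$ be polar and $x\in\sA_X$. For rational $d\geq0$ such that $X_r=0$ for $r\leq d$, define:
\[
\fh_{x,d}=\bigoplus_r\fg^{(r)}_{x,>\max(d,r/2)},\qquad H_{x,d}=\exp(\fh_{x,d}).
\]
This is a subalgebra, $\theta_X$ is a character of it, and $\fh_{x,0}=\fh_x$. Say $(X,x,d)$ \emph{occurs} if $\sC^{H_{x,d},\theta_X}\neq0$. Since $\sC$ is the colimit of its invariants under congruence subgroups, $(0,0,d)$ occurs for $d\gg0$.

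Fix $X$. The groups $H_{x,d}$ are constant on the cells of a locally finite rational hyperplane arrangement in the variables $(x,d)$, and they can only shrink on the boundary of a cell. So the occurring pairs form a union of closed cells. This union is stable under the cocompact lattice $X_*(T_X)$. Therefore, if it is non-empty, $d$ attains a minimum on it.

Let $(X,x,d)$ achieve this minimum, and suppose $d>0$. We will find a semisimple $Y_s\in\fg^{(0)}_{x,-d}$ such that $X'=X+Y_s$ is polar and some $(X',y,d')$ occurs with $d'<d$. By minimality $Y_s\neq0$, so $d\in\frac1N\bZ$. The procedure therefore terminates, with $d=0$. Lemma \ref{l:wall} (1) and the observation above then produce a type.
\end{step}

\begin{step}
Let $\mathfrak a=\fh_{x,d}\oplus\bigoplus_{r<2d}\fg^{(r)}_{x,d}$. The quotient $\mathfrak a/\fh_{x,d}$ is abelian. So there is $Y\in\bigoplus_{r<2d}\fg^{(r)}_{x,-d}$ such that $\sC$ has non-zero invariants for $(\exp\mathfrak a,\theta_{X+Y})$.

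For $d<r<2d$ and $a\in\fg^{(r)}_{x,r-d}$, the element $\exp(a)$ normalizes $\mathfrak a$. It changes $X+Y$ by $[a,X_r]$ and by terms in $\bigoplus_{s<2d}\fg^{(s)}_{x,>-d}$, which vanish on $\mathfrak a$. As $\on{ad}X_r$ is invertible on $\fg^{(r)}$, we may assume $Y\in\fg^{(0)}_{x,-d}$.

Let $Y=Y_s+Y_n$ be the Jordan decomposition, whose terms lie in $\fg^{(0)}_{x,-d}$. Set $X'=X+Y_s$. By the graded Jacobson-Morozov theorem \cite{vinberg}, there is a cocharacter $\mu$ of $L_{X',x}$ acting on $Y_n$ with weight $2$. After conjugating by $L^\circ_{X,x}$, we may assume that $T_X$ contains a maximal torus of $L_{X',x}$ containing $\mu$. Then $X'$ is polar.
\end{step}

\begin{step}
Let $y=x+\epsilon\mu\in\sA_{X'}$, and choose $d'$ with $0<d-d'\ll\epsilon\ll1$. The algebra $\fh'_{y,d'}$ attached to $X'$ is $\mathfrak b\oplus V^+$, where:
\begin{itemize}
\item $\mathfrak b$ is the sum of $\fh_{x,d}$ and the non-negative $\mu$-weight spaces of $\bigoplus_{r<2d}\fg^{(r)}_{x,d}$;
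\item $V^\pm$ are the positive and negative $\mu$-weight parts of $\bigoplus_{r\geq2d}\fg^{(r)}_{x,r/2}$.
\end{itemize}
We have $\mathfrak b\subset\mathfrak a$, and $Y_n$ vanishes on $\mathfrak b$. So $\sC^{\exp\mathfrak b,\theta_{X'}}\neq0$.

Brackets of $V^\pm$ with $\mathfrak b\oplus V^+\oplus V^-$ lie in $\fh_{x,d}$, and $\theta_{X'}$ kills $[V^\pm,\mathfrak b]$ by (W2). So the Heisenberg group of $V^+\oplus V^-$ acts on $\sC^{\exp\mathfrak b,\theta_{X'}}$ with exponential central character. By Stone-von Neumann, the invariants for the Lagrangian $V^+$ are non-zero. That is, $(X',y,d')$ occurs.\qedhere
\end{step}
\end{proof}

\section{Extensions between induced modules}\label{s:ext}

\subsection{}

In this section, we fix a polar element $X$ and assume $c\neq0$. For generic $x\in\sA_X$ and $\nu\in\ft_X^*$, define:
\[
M(x,\nu)=\on{ind}_{\ft_X\oplus\fh_x}^{\widehat\fg_\kappa}(\nu+\theta),\qquad
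\overline M(x,\nu)=\on{ind}_{\ft_X\oplus\fj_x}^{\widehat\fg_\kappa}(\nu+\theta).
\]
The space $\Lambda$ acts on $M(x,\nu)$ by commuting endomorphisms, and the Koszul complex is a finite resolution of $\overline M(x,\nu)$.

\subsection{Centers}

We identify $\ft_X^*$ with $\ft_X$ using $(-,-)$, and write $\bar x$ for the orthogonal projection of $x$ to $\ft_X$. Choose a $K$-basis $\{v\}$ of $\fg((t))$ consisting of weight vectors. With $\{-\}$ denoting fractional part, set:
\[
\rho_x=\frac12\sum_v\Big(\frac12-\{\wt_v(x)\}\Big)\,d\wt_v,\qquad
y(x,\nu)=x+\frac{\nu-\kappa\bar x+\rho_x}{c}.
\]
We call the $k$-point $y(x,\nu)$ of $\sA_X$ the \emph{center} of $M(x,\nu)$. For $X=0$ and $x$ in the fundamental alcove, it is $(\nu+\rho)/c$.

For generic $x,x'$, let $\mathfrak i$ be the finite-dimensional span of the weight vectors that are negative at $x$ and positive at $x'$. Let $\iota$ be minus the sum of the weights of $\mathfrak i$.

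A \emph{symmetry} is an element $w\in G(K)$ that fixes each $X_r$, normalizes $T_X$, and conjugates the operators $D_z$ for $z\in\sA_X$ among themselves. It acts on $\sA_X$ by an affine isometry, with $\on{Ad}_wD_z=D_{wz}$, and it permutes the weights.

\begin{lem}\label{l:center}
\begin{enumerate}
\item $y(x',\nu+d\iota)=y(x,\nu)$.
\item For a symmetry $w$, we have $w\cdot M(x,\nu)\simeq M(wx,\nu')$, where $\nu'$ satisfies $y(wx,\nu')=w\,y(x,\nu)$.
\end{enumerate}
\end{lem}

\begin{proof}
The sum $\sum_v(d\wt_v)^2$ is the Killing form $2h^\vee(-,-)$ on $\ft_X$. So $\rho_x+h^\vee\bar x$ is constant away from the walls, and the same is true of $y(x,\nu)$.

Now move from $x$ to $x'$. When a weight $\wt_a$ passes from negative to positive, $\rho_x$ jumps by $\frac12d\wt_a$. The opposite weight contributes the same amount. The total jump is $-d\iota$, which gives (1).

The splitting \eqref{eq:split} is the only one with cocycle $\kappa\langle D_xa,b\rangle$, as $\fg((t))$ is perfect. So $w$ carries the splitting for $x$ to the splitting for $wx$. In this splitting, $\ft_X$ acts on the generator of $M(x,\nu)$ by $\nu-\kappa\bar x$. Both this vector and $\rho_x$ therefore transform by the linear part of $w$, which gives (2).
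\end{proof}

\subsection{The main calculation}

\begin{prop}\label{p:ext}
\begin{enumerate}
\item Let $y=y(x,\nu)$ and $y'=y(x',\nu')$. If $\RHom(M(x',\nu'),M(x,\nu))\neq0$, then the affine function:
\[
\beta(z)=\frac c2\big(|y'-z|^2-|y-z|^2\big)
\]
is a sum, possibly empty, of weights that are positive at both $x$ and $x'$.
\item The $\nu$-eigenspace of $\ft_X$ on $H^\bullet(\fj_x,\overline M(x,\nu)\otimes\theta^{-1})$ is one-dimensional.
\end{enumerate}
\end{prop}

\begin{proof}
\begin{step}
We begin by contracting $\widehat\fg_\kappa$. Use the generators $\tilde a=a-\theta(a)\cdot1$, and give $1$ weight zero. Then:
\[
[\tilde a,\tilde b]=\widetilde{[a,b]}+\big(\theta([a,b])+\kappa\langle t\partial_ta,b\rangle\big)\cdot1.
\]
It is convenient to modify the generators by \eqref{eq:split}, so the last cocycle becomes $\kappa\langle D_xa,b\rangle$. For $a,b\in\fg^{(r)}$, it is non-zero only if $\wt_a+\wt_b=-r$, and it pairs distinct $\fg^{(r)}$ to zero. Together with (W1) and (W2), this shows that the bracket never lowers weights.

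Let $\fL$ be the Lie algebra obtained by keeping only the weight-preserving terms. It is the semidirect product of $\widehat\fg^{(0)}_\kappa$ and a Heisenberg algebra on $\oplus_{r>0}\fg^{(r)}$, whose bracket on $\fg^{(r)}$ is $\langle X_r,[a,b]\rangle$. Up to the choice of splitting, it does not depend on $x$.

Assign weights to PBW monomials in $M(x,\nu)$, with the generator in weight zero. The associated graded module $N=\gr M(x,\nu)$ is the $\fL$-module induced from $\ft_X\oplus\fL_{x,>0}$, where $\fL_{x,>0}$ is the part positive at $x$.

Similarly, filter the continuous Chevalley complex:
\[
C^\bullet(\fh_{x'},M(x,\nu)\otimes\theta^{-1})
\]
by the value of the weight at $x$. The differential does not lower this value. The values form a discrete set, and they are bounded above because $\mathfrak i$ is finite-dimensional. So the filtration by subcomplexes is exhaustive and begins with zero. We obtain a convergent, $\ft_X$-equivariant spectral sequence starting from:
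\[
E=H^\bullet(\fL_{x',>0},N).
\]
This space is graded by affine functions $\varphi$, and $\ft_X$ acts on $E_\varphi$ by $\nu+d\varphi$. Under the hypothesis of (1), there is a $\varphi$ with $E_\varphi\neq0$ and $\nu+d\varphi=\nu'$.
\end{step}

\begin{step}
Next, we bound the possible $\varphi$. The space $\mathfrak i$ is a nilpotent subalgebra of $\fL_{x',>0}$, and $N$ is free over $U(\mathfrak i)$. So the first page of the Hochschild-Serre spectral sequence for this subalgebra has the same weights as:
\[
\det(\mathfrak i)^*\otimes\Lambda^\bullet(\fL_{x',>0}/\mathfrak i)^*\otimes N/\mathfrak iN.
\]
The last factor is spanned by monomials in $V$ and in weight vectors that are negative at both $x$ and $x'$. Therefore, $E_\varphi\neq0$ implies $\varphi=\iota-\beta'$, where $\beta'$ is a sum of weights positive at both points.

The part with $\beta'=0$ is $\det(\mathfrak i)^*\otimes\on{Sym}V$, and it lies in a single cohomological degree. Hence $E_\iota\neq0$.
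\end{step}

\begin{step}
We claim that there is a natural operator $\mathsf L$ on smooth $\fL$-modules with $[\mathsf L,a]=-\wt_a(x')\,a$, which acts on the generator of $\gr M(x',\nu')$ by:
\begin{equation}\label{eq:delta}
\Delta(\nu')=\frac c2\,|y(x',\nu')-x'|^2+\text{a constant independent of }\nu'.
\end{equation}

Let $\mathfrak m\subset\fg$ be the centralizer of the elements $X_r|_{t=1}$. Then $\fg/\mathfrak m$ is a symplectic representation of $\mathfrak m$. Smooth $\fL$-modules are twisted modules for the vertex algebra generated by the level $\kappa$ currents of $\mathfrak m$ and the $\beta\gamma$-fields of $\fg/\mathfrak m$. The twist is the finite order automorphism recording the values $\wt(x')$ modulo $\bZ$.

Subtract from each current its quadratic expression in the $\beta\gamma$-fields. The new currents commute with those fields, and their level is $\kappa(-,-)+\frac12\on{tr}_{\fg/\mathfrak m}$. Adding half the Killing form of $\mathfrak m$ gives $c\,(-,-)$, which is non-degenerate on $\mathfrak m$. So the Sugawara construction applies. Let $\mathsf L$ be the sum of its zero mode and the energy operator of the $\beta\gamma$-system.

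The eigenvalue is given by the standard normal ordering formulae for twisted modules \cite{kw}. Write $\rho_{x'}=\rho^0+\rho^1$, where $\rho^0$ collects the terms with $v\in\fg^{(0)}$. The zero modes of the new currents of $\ft_X$ act on the generator by $\lambda=\nu'-\kappa\bar x'+\rho^1$. The Sugawara zero mode acts by $|\lambda+\rho^0|^2/2c$ plus a constant, and the energy operator acts by a constant. This is \eqref{eq:delta}.
\end{step}

\begin{step}
On the category of graded smooth $\fL$-modules, $\mathsf L$ plus the value of the grading at $x'$ is a natural endomorphism of the identity functor. It acts on $N$ by a scalar $f$, because the graded endomorphisms of $N$ form the Weyl algebra of $V$, whose center is $k$.

By Shapiro's lemma, $E_\varphi$ computes $\on{Ext}$s from $\gr M(x',\nu+d\varphi)$ to the shift of $N$ by $\varphi$, among graded modules with semisimple $\ft_X$-action. So:
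\begin{equation}\label{eq:casimir}
E_\varphi\neq0\ \Longrightarrow\ \Delta(\nu+d\varphi)=f-\varphi(x').
\end{equation}
Apply this to $\varphi=\iota$ and to $\varphi=\iota-\beta'$, and subtract. By Lemma \ref{l:center} (1), we obtain:
\[
\beta'(x')=\Delta(\nu')-\Delta(\nu+d\iota)=\frac c2\big(|y'-x'|^2-|y-x'|^2\big).
\]
Moreover, $d\beta'=\nu+d\iota-\nu'=c\,(y-y')$. So $\beta'=\beta$, which proves (1).
\end{step}

\begin{step}
For (2), run the same argument with $x'=x$, and with $\fj_x$ and $\overline M$ in place of $\fh_x$ and $M$. Now $f=\Delta(\nu)$. A class on which $\ft_X$ acts by $\nu$ has $d\varphi=0$, so \eqref{eq:casimir} forces $\varphi=0$. The weight zero part of the graded complex is $C^\bullet(\Lambda,\on{Sym}(V/\Lambda))$, with $\Lambda$ acting by derivatives. Its cohomology is $k$.\qedhere
\end{step}
\end{proof}

\section{Localization}

\subsection{}

In this section, we prove Theorem \ref{t:loc}. Fix a type $(X,x,\chi)$.

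\subsection{The centralizer}\label{ss:centralizer}

Let $G^0$ be the centralizer of the $X_r$, a connected reductive group over $K$ with Lie algebra $\fg^{(0)}$.

After adjoining a root of $t$ and conjugating by $t^x$, the operator $D_x$ becomes $t\partial_t$. The group $G^0$ becomes a constant Levi subgroup of $G$, and the Galois action becomes a finite order automorphism $\sigma$ of it. The $\sigma$-fixed vectors in the centralizer of $\ft_X$ form $\ft_X$, which is central there. A finite order automorphism of a non-zero semisimple Lie algebra has non-zero fixed vectors, so this centralizer is a Cartan subalgebra.

Thus $G^0$ is quasi-split, $T_X$ is a maximal split torus of it, and $I^0=T_X\ltimes\exp(\fg^{(0)}_{x,>0})$ is an Iwahori subgroup. By the Bruhat decomposition \cite{pr}, each double coset in $I^0\backslash G^0(K)/I^0$ meets the normalizer of $T_X$.

In the above coordinates, an element of this normalizer has the form $n\,t^\mu\exp(a)$, with $n$ constant and $a$ of positive degree in the Cartan. The last factor lies in $I^0$, and the product of the first two is a symmetry. So every double coset contains a symmetry.

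\begin{lem}\label{l:support}
Let $M=M(x,\nu)$ and $g\in G(K)$. If $\RHom(g\cdot M,M)\neq0$, then $g\in S_x^\circ\,w\,S_x^\circ$ for a symmetry $w$ with $\RHom(w\cdot M,M)\neq0$.
\end{lem}

\begin{proof}
Since $T_X$ fixes $V$, the group $S_x^\circ$ normalizes $\ft_X\oplus\fh_x$ and preserves the character $\nu+\theta$. So it fixes $M$ up to isomorphism. As $I^0\subset S_x^\circ$, it suffices to show that $g\in S_x^\circ\,G^0(K)\,S_x^\circ$.

The module $M$ is $(H_x,\theta)$-equivariant. So $\theta$ and its conjugate by $g$ agree on the intersection of $\fh_x\oplus k$ and its conjugate in $\widehat\fg_\kappa$. They therefore extend to a common functional on $\widehat\fg_\kappa$. The coadjoint action is the gauge action on $\kappa$-connections. Hence $g$ conjugates one operator of the form:
\[
\nabla=\pm\kappa D_x+X+B,\qquad B\in\fh_x^\perp=\oplus_r\fg^{(r)}_{x,\geq-r/2}
\]
to another. The sign is fixed by conventions and plays no role.

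We claim that any such $\nabla$ is conjugate under $\exp(\fs_x)$ to one with $B\in\fg^{(0)}_{x,\geq0}$. Define the \emph{order} of $b\in\fg^{(r)}_{x,j}$ to be $j+r/2$. Suppose $b$ is a component of $B$ with $r>0$, of least order among such components. Choose $a\in\fg^{(r)}_{x,j+r}\subset\fs_x$ with $[a,X_r]=-b$. Conjugation by $\exp(a)$ removes $b$. By the bracket rules of \S\ref{ss:polar}, every other new term lies in $\fg^{(0)}_{x,\geq0}$ or has larger order. Orders are discrete, so this process converges, proving the claim.

We may therefore assume that $g$ conjugates $\nabla$ to $\nabla'$, with $B,B'\in\fg^{(0)}_{x,\geq0}$. In a faithful representation of $G$, we have:
\[
\pm\kappa D_x(g)+[X,g]+B'g-gB=0.
\]
Decompose the matrix algebra under the $\on{ad}X_r$, as we did for $\fg((t))$. The left hand side preserves this decomposition. On the summand with index $r>0$, its term of lowest degree is the injective operator $\on{ad}X_r$. So $g$ lies in the summand with index $0$, that is, $g\in G^0(K)$.
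\end{proof}

\subsection{Regular weights}

This is the only place where we use the bound on the numerator.

\begin{lem}\label{l:regular}
Let $c_0=\pm p/q$ in lowest terms, with $p\geq h$. Then every coset of $c_0^{-1}X^*(T_X)$ in $\sA_X$ contains a point on no root wall.
\end{lem}

\begin{proof}
Let $\Phi^0$ be the relative root system of $G^0$. Suppose $y$ lies on a root wall with linear part $a\in\Phi^0$. Then $a$ is a root of $L^\circ_{X,y}$, so its coroot $a^\vee$ extends to a map $SL_2\to L_y$. This map lifts to the simply connected cover of the derived group of $L_y$. So $a^\vee$ is an integer combination of coroots $\alpha^\vee$ of $L_y$. For these, $\alpha(y)\in\bZ$, so $(y,\alpha^\vee)\in\bZ$.

It therefore suffices to arrange that $(y,a^\vee)\notin\bZ$ for all $a\in\Phi^0$. This condition is invariant under translation by $X^*(T_X)$. As $p$ and $q$ are coprime, we may look for $y$ in a coset of $\frac1pX^*(T_X)$.

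The simple coroots $a_i^\vee$ of $\Phi^0$ are the $\sigma$-orbit sums of the absolute simple coroots of $G^0$. Because $G$ is simply connected, they form part of a basis of $X_*(T_X)$. So we can choose $y$ with $0<(y,a_i^\vee)\leq1/p$ for all $i$.

It remains to note that coroots of $\Phi^0$ have height at most $h-1$. The simple factors of a Levi subgroup of $G$ have Coxeter number at most $h$. The foldings of $A_{2n-1}$, $D_n$ and $E_6$, and the triality folding of $D_4$, preserve the Coxeter number. Finally, $A_{2n}$ folds to $BC_n$, where the largest height is $2n$.
\end{proof}

\subsection{Proof of Theorem \ref{t:loc}}

\begin{proof}
\setcounter{steps}{0}
\begin{step}
First, we choose the chamber and the weight. Fix a $\bQ$-linear map $\pi:k\to\bQ$ with $\pi(1)=1$, and put $c_0=\pi(c)$. If $c$ is irrational, we arrange that $c_0=h$. In all cases, $c_0$ satisfies the hypothesis of Lemma \ref{l:regular}.

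For $\nu$ lifting $\chi$, define:
\[
y_0=c_0^{-1}\,\pi\big(c\cdot y(x,\nu)\big)\in\sA_X.
\]
As $\nu$ varies, these points form a coset of $c_0^{-1}X^*(T_X)$. By Lemma \ref{l:center} (1), this coset does not depend on $x$. Choose a point $y_0$ of it that lies on no root wall. By Lemma \ref{l:wall}, we may move $x$ to a chamber whose closure contains $y_0$. Let $\nu$ be the corresponding lift of $\chi$.

Write $M=M(x,\nu)$, $\overline M=\overline M(x,\nu)$, $J=J_x$, $\fj=\fj_x$ and $S=S_{y_0}$. Then $S$ is a closed subgroup of $G(K)$ containing $S_x^\circ$, with finitely many components. Its identity component is $S^\circ=T_X\ltimes\exp(\fs_{y_0})$, and $J/H_{y_0}$ is a Lagrangian in $V_{y_0}$.
\end{step}

\begin{step}\label{st:vanish}
We claim that if $g$ is a point of $G(K)$ over any extension of $k$ with $\RHom(g\cdot\overline M,\overline M)\neq0$, then:
\[
g\in T_XJ\quad\text{or}\quad g\in S\setminus S^\circ.
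\]
The Koszul resolution shows that $\RHom(g\cdot M,M)\neq0$. Let $w$ be the symmetry provided by Lemma \ref{l:support}, and let $y=y(x,\nu)$. By Lemma \ref{l:center} (2) and Proposition \ref{p:ext} (1), the function:
\[
\beta(z)=\frac c2\big(|y-w^{-1}z|^2-|y-z|^2\big)=\frac c2\big(|w^{-1}z|^2-|z|^2\big)-(cy,\,w^{-1}z-z)
\]
is a sum of weights that are positive at $x$ and at $wx$. In particular, $\beta$ takes rational values on $\sA_X$, and it is non-negative at $y_0$ and at $wy_0$.

The last expression is $\bQ$-linear in the pair $(c,cy)$. Applying $\pi$, we may replace $c$ by $c_0$ and $y$ by $y_0$. This gives:
\[
\beta(y_0)=\frac{c_0}2|wy_0-y_0|^2,\qquad\beta(wy_0)=-\frac{c_0}2|wy_0-y_0|^2.
\]
Both are non-negative, so $wy_0=y_0$. Therefore $w\in L_{X,y_0}$, and $g\in S$.

Finally, an element of $S^\circ\setminus T_XJ$ normalizes $J$ and changes the character $\theta$, since $J/H_{y_0}$ is Lagrangian. For such $g$, the objects $g\cdot\overline M$ and $\overline M$ are orthogonal. This proves the claim.
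\end{step}

\begin{step}
We now construct the functors. Let $I_\nu$ be the injective hull of the $\on{Sym}(\ft_X)$-module $k_\nu$, and set:
\[
M^+=\on{ind}_{\fj}^{\widehat\fg_\kappa}(\theta),\qquad
\widehat M=\on{ind}_{\ft_X\oplus\fj}^{\widehat\fg_\kappa}(I_\nu\otimes\theta).
\]
The module $\widehat M$ is a union of iterated extensions of $\overline M$. It lies in $\gmod^\tau$, so it defines an equivariant functor $\Gamma:\sQ_\tau\to\gmod$ with $\Gamma(\delta_\tau)=\widehat M$.

The module $M^+$ is compact and $(J,\theta)$-equivariant. So the continuous functor $\RHom(M^+,-)$ defines an equivariant functor of matrix coefficients:
\[
m:\gmod\to\sQ.
\]
The $!$-fiber of $m(N)$ at $g$ is $\RHom(g\cdot M^+,N)$.

The algebra $\on{Sym}(\ft_X)$ acts on $M^+$ by right multiplication, and hence on $m$. Let $m_\nu$ be the local cohomology of $m$ at $\nu$, which is again continuous and equivariant. The fiber of $m_\nu(N)$ at $g$ vanishes if and only if its Koszul complex at $\nu$ does, that is, if and only if $\RHom(g\cdot\overline M,N)=0$.
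\end{step}

\begin{step}
By Step \ref{st:vanish}, $m_\nu(\widehat M)$ is supported on the disjoint union of the closed subvarieties $T_XJ/J$ and $(S\setminus S^\circ)/J$. Let $F$ be the direct summand supported on the first. It is a $\chi$-monodromic complex on $T_XJ/J=T_X$, because $\widehat M$ is $\chi$-monodromic.

Induction from $\ft_X\oplus\fj$ is $T_X$-equivariant, and convolution with the character sheaf $\chi$ sends $I_\nu$ to a shift of $k_\nu$. So $\chi\star\widehat M$ is a shift of $\overline M$. Up to shift, the fiber of $\chi\star F$ at the identity is therefore the fiber of $m_\nu(\overline M)$. This is the $\nu$-eigenspace of $H^\bullet(\fj,\overline M\otimes\theta^{-1})$, which is one-dimensional by Proposition \ref{p:ext} (2).

Under the Mellin transform, $F$ is thus a complex of $\on{Sym}(\ft_X)$-modules supported at $\nu$ with $\RHom(k_\nu,F)$ one-dimensional. Such a complex is a shift of $I_\nu$. That is, $F\simeq\delta_\tau[n]$ for some $n$.

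Let $\Gamma^\dagger$ be $m_\nu[-n]$ followed by the projection $\sQ\to\sQ_\tau$. Then $\delta_\tau$ is a direct summand of $\Gamma^\dagger\Gamma(\delta_\tau)$. Equivariant endofunctors of $\sQ_\tau$ are the same as objects of $\sQ_\tau^\tau$, by evaluation at $\delta_\tau$. So $\on{id}_{\sQ_\tau}$ is a direct summand of $\Gamma^\dagger\Gamma$.\qedhere
\end{step}
\end{proof}

\section{Applications}

\subsection{Generation}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\sC_0\subset\sC$ be the subcategory generated by the images of the equivariant functors from $\gmod$. It is $G(K)$-stable. Suppose $\sC/\sC_0\neq0$.

By Proposition \ref{p:exhaust}, there is a type $\tau$ over some $k'$ with $(\sC/\sC_0)_{k'}^\tau\neq0$. The projector onto $\tau$-invariants commutes with the quotient functor. So some $\mathcal F\in\sC_{k'}^\tau$ has non-zero image in the quotient.

Let $f:\sQ_\tau\to\sC_{k'}$ be the equivariant functor with $f(\delta_\tau)=\mathcal F$. By Theorem \ref{t:loc} over $k'$, $\mathcal F$ is a direct summand of an object in the image of:
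\[
f\Gamma^\dagger:(\gmod)_{k'}\to\sC_{k'}.
\]
The source is generated by objects extended from $k$, and the composite $\gmod\to(\gmod)_{k'}\to\sC_{k'}\to\sC$ is equivariant. So the object of $\sC$ underlying $\mathcal F$ lies in $\sC_0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
(1) By Theorem \ref{t:main}, a stable subcategory $\sC'$ is generated by the images of the functors in $\KM(\sC')$. This gives injectivity.

Conversely, given an $\HC_\kappa$-stable $\sD\subset\KM(\sC)$, let $\sC'$ be generated by the images of the functors in $\sD$. The functor $\gmod\otimes\sD\to\sC'$ has zero cokernel. Since $\KM$ commutes with colimits and tensor products, so does $\HC_\kappa\otimes\sD\to\KM(\sC')$. Hence $\KM(\sC')=\sD$.

(2) If the functor is an equivalence on Kac-Moody models, then the cones of the unit and the counit vanish on the image of every equivariant functor from $\gmod$. By Theorem \ref{t:main}, they vanish.

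(3) Such an object acts by zero on the image of every equivariant functor $\gmod\to D_\kappa(G(K))$. By Theorem \ref{t:main}, it acts by zero on the unit object.
\end{proof}

\subsection{Reconstruction}

\begin{proof}[Proof of Theorem \ref{t:morita}]
Write $\mathbb L(\sC)=\gmod\otimes_{\HC_\kappa}\KM(\sC)$, and let $\varepsilon_\sC:\mathbb L(\sC)\to\sC$ be the counit. It is an equivalence for $\sC=\gmod$. The class of $\sC$ for which it is an equivalence is closed under colimits and under tensoring with DG categories. By Theorem \ref{t:loc}, it suffices to show that this class is closed under summands.

Suppose we have $A:\sC\to\sC'$ and $B:\sC'\to\sC$ with $\on{id}_\sC$ a direct summand of $BA$, and suppose $\varepsilon_{\sC'}$ is an equivalence. For $\mathcal F,\mathcal G\in\sC$, the functors $A$ and $B$ and the splitting exhibit $\RHom(\mathcal F,\mathcal G)$ as a retract of $\RHom(A\mathcal F,A\mathcal G)$. The same holds for $\mathbb L(\sC)$, compatibly with $\varepsilon$. So the map induced by $\varepsilon_\sC$ on $\RHom$s is a retract of an isomorphism, and $\varepsilon_\sC$ is fully faithful.

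Its essential image is closed under direct summands. It contains the image of $B$, because $B\varepsilon_{\sC'}=\varepsilon_\sC\mathbb L(B)$. So it is all of $\sC$.

The final assertion of the theorem follows by adjunction.
\end{proof}

\subsection{Small integral levels}

\begin{proof}[Proof of Proposition \ref{p:bad}]
For integral $\kappa$, the central extension of $G(K)$ by $\mathbb G_m$ trivializes the twisting, so $\Vect$ is an object of $G(K)\mod_\kappa$. Let $z:\gmod\to\Vect$ be equivariant, and let $I$ be an Iwahori subgroup. For any $N$, we have $z(\Av_*^IN)\simeq H^\bullet_{dR}(T)\otimes z(N)$. The category $\gmod^I$ is generated by the Verma modules $M_\lambda$ with $\lambda$ integral. So it suffices to show that each $z(M_\lambda)$ vanishes.

Let $s$ be a simple affine reflection, and let $\Av^s$ denote averaging from $I$ to the corresponding parahoric. Then:
\[
z(\Av^sM_\lambda)\simeq H^\bullet_{dR}(\mathbb P^1)\otimes z(M_\lambda).
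\]
By Borel-Weil-Bott for $SL_2$, the objects $\Av^sM_\lambda$ and $\Av^sM_{s\cdot\lambda}$ agree up to shift, and both are zero if $s\cdot\lambda=\lambda$. So the vanishing of $z(M_\lambda)$ depends only on the dot orbit of $\lambda$, and it holds if some element of the orbit is fixed by a simple reflection.

The weight $\lambda+\rho$ has level $c\neq0$, so it is conjugate to a dominant or antidominant weight. If this weight lay on no wall, its level would have absolute value at least $h^\vee$. So it is fixed by a simple reflection, and $z=0$.
\end{proof}

\end{document}
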